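\documentclass[11pt]{amsart}
\usepackage[paper=a4paper,text={147mm,230mm},centering]{geometry}
\usepackage{amssymb}
\usepackage[bookmarks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{intro-signature}{Theorem~\ref{theorem:signature}}
\newtheorem*{intro-hopf}{Theorem~\ref{theorem:hopf}}
\newtheorem*{intro-knots}{Theorem~\ref{theorem:knots}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\N{\mathcal{N}}
\def\U{\mathcal{U}}
\def\K{\mathcal{K}}
\def\F{\mathcal{F}}
\def\I{\mathcal{I}}
\def\E{\mathcal{E}}
\def\O{\mathcal{O}}
\def\Ker{\operatorname{Ker}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Frac{\operatorname{Frac}}
\def\rank{\operatorname{rank}}
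\def\sgn{\operatorname{sgn}}
\def\Bl{B\ell}
\def\rhot{\rho^{(2)}}
\def\bt{b^{(2)}}
\def\Ospin{\Omega^{\mathrm{spin}}}

\begin{document}

\title[Half-integer heights]
{Half-integer heights in Whitney tower and grope concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Whitney towers, Gropes, Link concordance, Solvable filtration,
Amenable $L^2$-signatures, Triple cup products}

\begin{abstract}
For every $h\in\frac12\Z$ with $h>2$, we construct links with two
unknotted components which are height $h$ grope concordant to the Hopf
link but not height $h+0.5$ Whitney tower concordant to it.  This was
known for integers $h$ by work of Cha.  We also remove the Betti number
hypotheses from Cha's Amenable Signature Theorem for solvable cobordism.
The new links are detected by twisted triple cup products rather than
by signatures.  As an application we show that the quotient
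$\F_{n.5}/\F_{n+1}$ of the Cochran-Orr-Teichner filtration of the knot
concordance group has infinite rank for every $n\ge1$.  For $n=0$ we show
that it is trivial: every algebraically slice knot is $1$-solvable.
\end{abstract}

\maketitle

\section{Introduction}

Symmetric \emph{Whitney towers} and \emph{gropes} stand in for embedded
disks and annuli in dimension four.  The quality of the approximation is
measured by a \emph{height}, which runs through the half-integers.  So
there are two kinds of steps, from $n$ to $n.5$ and from $n.5$ to~$n+1$.
Beginning with the work of T. Cochran, K. Orr, and P.
Teichner~\cite{COT03}, $L^2$-signatures have shown that steps of the first
kind are nontrivial in many settings (e.g., see
\cite{CT07,CHL09,Hor10,Cha14b}).  Much less is known about the second
kind.  C. Otto detected these steps by Milnor's invariants, for links
whose number of components is large compared with~$n$~\cite{Ott14}.
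Knots, and two-component links with linking number one, have no such
invariants.  In this article we deal with these two cases.

\subsubsection*{Amenable signature theorem}

J. C. Cha developed the theory for bordered 3-manifolds in~\cite{Cha14b}.
He proved that amenable Cheeger-Gromov invariants, over groups of derived
length at most $n+1$, vanish on the boundary of an $(n+1)$-solvable
cobordism.  For an $n.5$-solvable cobordism he reached the same conclusion
when a first $L^2$-Betti number is either zero or sufficiently large
\cite[Theorem~3.2]{Cha14b}.  We first show that no hypothesis of this kind
is needed.

\begin{intro-signature}
Let $W$ be an $H_1$-cobordism between bordered 3-manifolds $M$ and $M'$
which has an $(n+1)$-lagrangian, for instance an $n.5$-solvable cobordism.
Let $\phi\colon\pi_1(W)\to G$ be a homomorphism to an amenable group in
Strebel's class $D(\Q)$ or $D(\Z/p)$ with $G^{(n+1)}=\{e\}$.  Then
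$\rhot(M\cup_\partial-M',\phi)=0$ and $\bt_1(M;\N G)=\bt_1(M';\N G)$.
\end{intro-signature}

For $n=0$ and one-dimensional unitary representations of link groups, the
analogous statement is due to A. Conway, M. Nagel, and E.
Toffoli~\cite{CNT20}.  Theorem~\ref{theorem:signature} implies that these
signatures cannot separate $n.5$-solvable from $(n+1)$-solvable cobordism.

\subsubsection*{Concordance to the Hopf link}

Our main result covers both kinds of steps.

\begin{intro-hopf}
For every $h\in\frac12\Z$ with $h>2$, there are links with two unknotted
components which are height $h$ grope concordant to the Hopf link, but not
height $h+0.5$ Whitney tower concordant to the Hopf link.
\end{intro-hopf}

Since a grope concordance gives a Whitney tower concordance of the same
height~\cite{Sch06}, both equivalence relations become strictly finer at
each of these steps.  The case of integers $h$ is
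\cite[Theorem~4.1]{Cha14b}; all the other cases are new.  For further work
on invariants of these links at low heights, see
\cite{CFP14,Kim15,CNT20,CCS26}.

\subsubsection*{Application to the solvable filtration}

Let $\{\F_h\}$ be the filtration of the knot concordance group defined
in~\cite{COT03}.  The groups $\F_n/\F_{n.5}$ have infinite
rank~\cite{CHL09}, while it has been open, for every $n$, whether
$\F_{n.5}/\F_{n+1}$ is trivial.  C. Davis, T. Martin, Otto, and J. Park
proved that algebraically slice knots of genus one, and certain ones of
higher genus, are $1$-solvable, and suggested that
$\F_{0.5}=\F_1$~\cite{DMOP19}.  We answer the question for all~$n$.

\begin{intro-knots}
\textup{(1)} For every $n\ge1$, $\F_{n.5}/\F_{n+1}$ contains a free
abelian group of infinite rank, generated by knots which bound gropes of
height $n+2.5$ in~$D^4$.
\textup{(2)} $\F_{0.5}=\F_1$.
\end{intro-knots}

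\subsubsection*{Triple products}

Our examples are obtained by a Borromean surgery along curves which lie
deep in the derived series, and our obstruction is a triple cup product.
The closest earlier work is that of Park and M. Powell~\cite{PP22}.  They
used the image of the fundamental class in the third homology of a
metabelian group, and attribute earlier versions of this idea to Cochran,
S. Harvey, Orr, and Teichner.  Their obstruction applies when the
Alexander module of the 3-manifold surjects onto that of the 4-manifold.
The triple torsion linking form of M. Freedman and V.
Krushkal~\cite{FK25} is likewise known to obstruct rational homology balls
under an additional hypothesis~\cite{Ste25}.

The difficulty is that a class in third homology may die when the module
is enlarged.  We overcome this by using \emph{injective} coefficient
modules, for which cohomology classes always extend.  In
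Section~\ref{section:triple} we construct nonzero invariant trilinear
forms on such modules, for poly-$\Z$ groups with an abelian normal
subgroup of rank at least two.  For knots and $n=0$ the relevant group is
$\Z$, and there we show that the class can always be killed.  The
remaining ingredients are the iterated satellite, Blanchfield duality, and
grope constructions of \cite{COT03,CT07,CHL09,Cha14b}.

Manifolds are compact and oriented.  All our constructions are smooth and
all our obstructions apply to topological manifolds, so the results hold
in both categories.  We write $E_L$ for the exterior of a link $L$, $M(K)$
for the zero-surgery manifold of a knot $K$, and $H$ for the Hopf link.

\section{Solvable cobordism and Blanchfield duality}

\subsection{Solvable cobordism}

We use the definitions of \cite[Section~2]{Cha14b}.  A 4-manifold $W$ with
$\partial W=M\cup_\partial-M'$ is an \emph{$H_1$-cobordism} if the
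inclusions induce $H_1(M)\cong H_1(W)\cong H_1(M')$.  Put $\pi=\pi_1(W)$
and $2r=\rank H_2(W,M)$.  An \emph{$n$-lagrangian} is a submodule of
$H_2(W;\Z[\pi/\pi^{(n)}])$ on which the intersection form $\lambda_n$
vanishes, and whose image in $H_2(W)$ maps isomorphically to a rank $r$
summand of $H_2(W,M)$, or equivalently of $H_2(W,M')$.  One calls $W$ an
\emph{$n$-solvable} (resp.\ \emph{$n.5$-solvable}) \emph{cobordism} if it
has an $n$-lagrangian (resp.\ $(n+1)$-lagrangian) with generators
$\ell_1,\ldots,\ell_r$, and classes
$d_1,\ldots,d_r\in H_2(W;\Z[\pi/\pi^{(n)}])$, such that
$\lambda_n(\ell_i,d_j)=\delta_{ij}$.

If two links are height $h+2$ grope concordant, then they are height $h+2$
Whitney tower concordant, and this implies that their exteriors are
$h$-solvably cobordant \cite[Theorems~2.9, 2.13, 2.16,
Remark~2.11]{Cha14b}.  A knot which bounds a grope of height $h+2$ lies in
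$\F_h$ \cite[Theorem~8.11]{COT03}, and the exterior of a knot in $\F_h$ is
$h$-solvably cobordant to that of the unknot.

\subsection{Standard cobordisms}
\label{subsection:standard}

Let $\Gamma$ be a poly-$\Z$ group.  Then $R=\Q\Gamma$ is a Noetherian
domain, with a skew field of fractions~$\K$.  The following is a variant
of the conditions used for Blanchfield bordisms in
\cite[Section~4.5]{Cha14b}.

\begin{definition}
Let $V$ be a connected 4-manifold.  A homomorphism
$\phi\colon\pi_1(V)\to\Gamma$ is \emph{admissible} if there are classes
$z_i\in H_2(V;R)$, with intersection matrix invertible over $R$, which
span $H_2(V;\K)$ together with the image of $H_2(\partial V;\K)$.
\end{definition}

If $W$ is an $N$-solvable cobordism and $\Gamma^{(N)}=\{e\}$, then every
$\phi\colon\pi_1(W)\to\Gamma$ is admissible.  Indeed, the $\ell_i$ and
$d_j$ have invertible intersection matrix, and
$\dim_\K H_2(W,M;\K)\le 2r$ by the proof of \cite[Theorem~4.13]{Cha14b}.

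Let $Z=X\cup X'$ be a closed 3-manifold, split along the boundary of a
handlebody~$X$.  Given an embedding of $X$ in a closed 3-manifold $Y$, let
$Y'$ be the result of replacing $X$ by~$X'$.  We need two cases.
\begin{enumerate}
\item \emph{Satellite construction.}  Here $Z=M(K)$, $X'=E_K$, and $X$ is
a neighborhood of a framed curve $\eta\subset Y$.  The meridian of $K$
becomes a parallel of~$\eta$.  When $\eta$ is an unknot in the complement
of a link $L$, the resulting link is denoted by $L(\eta,K)$.
\item \emph{Borromean surgery} \cite{Mat87,Hab00}.  Here $Z=T^3$ with its
genus three Heegaard splitting, and $X$ is a neighborhood of a
$\mathsf Y$-clasper.  The three leaves form a basis of $H_1(T^3)$.
\end{enumerate}
In both cases $H_1(X)\cong H_1(Z)\cong H_1(X')$, and $\pi_1(X)$ normally
generates $\pi_1(Z)$.  Gluing $Y\times[0,1]$ and $Z\times[0,1]$ along $X$
gives the \emph{standard cobordism} $U$ from $Y'$ to $Y\sqcup Z$.

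\begin{lemma}
\label{lemma:gluing}
Let $Y'$ be a component of $\partial V$, and $V'=V\cup_{Y'}U$.  Then
$H_1(V)\cong H_1(V')$.  Suppose $\phi\colon\pi_1(V')\to\Gamma$ is
admissible on $V$, and in the Borromean case suppose that it is trivial on
$\pi_1(X)$.  Then $\phi$ is admissible on~$V'$.
\end{lemma}

\begin{proof}
We have $U\simeq Y\cup_XZ=Y'\cup_{\partial X}X$.  The meridians of $X$ are
null-homologous in $X'$, which gives the first claim.  If $\phi$ is
trivial on $X$, then it is trivial on~$Z$.  If not, then $X$ is a solid
torus, and $X$ and $\partial X$ are acyclic over~$\K$.  In either case
$H_1(X;\K)\to H_1(Z;\K)$ is injective and
$H_2(X,\partial X;\K)\to H_1(Y';\K)$ is zero.  Hence $H_2(U;\K)$ is
spanned by classes from $Y\sqcup Z$, and $H_1(Y';\K)\to H_1(U;\K)$ is
injective.  The Mayer-Vietoris sequence for $V\cup U$ now shows that the
same classes $z_i$ work for~$V'$.
\end{proof}

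\subsection{Blanchfield duality}

For a closed 3-manifold $Y$ over $\Gamma$ which is acyclic over $\K$, the
Blanchfield pairing $\Bl$ on $H_1(Y;R)$ is defined by
\[
H_1(Y;R)\cong H^2(Y;R)\cong H^1(Y;\K/R)\to\Hom_R(H_1(Y;R),\K/R).
\]
It satisfies $\Bl(r\xi,s\xi')=r\Bl(\xi,\xi')\bar s$, and it is the
orthogonal sum over the components of~$Y$.  The next lemma is a version of
\cite[Theorem~4.4]{COT03}.

\begin{lemma}
\label{lemma:isotropic}
Suppose $\phi\colon\pi_1(V)\to\Gamma$ is admissible, and $Y$ is a union of
components of $\partial V$ which is acyclic over~$\K$.  Then $\Bl$
vanishes on the kernel of $H_1(Y;R)\to H_1(V;R)$.
\end{lemma}

\begin{proof}
Let $\xi$ lie in the kernel, and choose $D\in H_2(V,\partial V;R)$ with
boundary~$\xi$.  After subtracting an $R$-linear combination of the $z_i$,
we may assume that $D$ pairs trivially with every~$z_i$.  Since $\xi$ is
torsion, $D$ comes from $H_2(V;\K)$ after tensoring with~$\K$.  So it is a
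$\K$-linear combination of the $z_i$, and pairing with the $z_j$ shows
that this combination is zero.  Therefore the Poincar\'e dual of $D$ is
the Bockstein of some $u\in H^1(V;\K/R)$.  On $H_1(Y;R)$, $u$ evaluates as
$\pm\Bl(-,\xi)$, and of course $u$ kills the kernel.
\end{proof}

\section{Amenable signature theorem}

\begin{theorem}
\label{theorem:signature}
Let $W$ be an $H_1$-cobordism between bordered 3-manifolds $M$ and $M'$
which has an $(n+1)$-lagrangian.  Let $\phi\colon\pi_1(W)\to G$ be a
homomorphism to an amenable group in $D(k)$, $k=\Q$ or $\Z/p$, with
$G^{(n+1)}=\{e\}$.  Then $\rhot(M\cup_\partial-M',\phi)=0$ and
$\bt_1(M;\N G)=\bt_1(M';\N G)$.
\end{theorem}

The hypothesis on $G$ enters through the following estimate
\cite[Theorem~3.11]{Cha14a}, which builds on~\cite{CO12}.  Given a set of
$i$-cycles in a finitely generated free $\Z G$-chain complex $C_*$, the
$L^2$-codimension of their span in $H_i(\N G\otimes C_*)$ is at most the
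codimension of their span in $H_i(k\otimes C_*)$.

\begin{proof}
We use coefficients in the algebra $\U G$ of affiliated operators.  It is
flat over $\N G$ and von Neumann regular, so all modules below are
finitely generated projective, and the $L^2$-dimension is additive and
faithful \cite[Chapter~8]{Luc02}.  Let $2r=\rank H_2(W,M)$.  By
\cite[Lemma~3.5]{Cha14b}, $H_1(W,M;\U G)=0$ and $H_2(W,M;\U G)$ has
dimension~$2r$, and similarly for~$M'$.  Put
\[
c=\bt_1(M)-\bt_1(W),\qquad c'=\bt_1(M')-\bt_1(W).
\]
By the long exact sequences, the images $P\subset H_2(W,M;\U G)$ and
$P'\subset H_2(W,M';\U G)$ of $H_2(W;\U G)$ have dimensions $2r-c$ and
$2r-c'$.  The intersection form descends to $P$ and to~$P'$.  Let $b_+$
and $b_-$ be the dimensions of its positive and negative parts.

The lagrangian spans an $r$-dimensional subspace of $H_2(W,M;k)$.  By the
above estimate it spans a submodule of $P$ of dimension at least~$r$.
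This submodule is isotropic, so it meets every definite submodule
trivially.  Applying the same argument to $P'$, we obtain
\[
b_\pm\le r-c,\qquad b_\pm\le r-c'.
\]
On the other hand, the intersection form is the restriction to
$P\times P'$ of the nonsingular pairing between $H_2(W,M;\U G)$ and
$H_2(W,M';\U G)$.  Hence its rank satisfies
\[
b_++b_-\ge 2r-c-c'.
\]
It follows that all four upper bounds are equalities.  So $c=c'$ and the
$L^2$-signature $b_+-b_-$ is zero.  The ordinary signature is zero by the
case of the trivial group.  The $\rhot$-invariant is the difference of the
two signatures.
\end{proof}

\section{Triple products over poly-$\Z$ groups}
\label{section:triple}

Let $V$ be a 4-manifold over $\Gamma$.  Let $\E_1,\E_2,\E_3$ be left
$R$-modules, and $\tau\colon\E_1\times\E_2\times\E_3\to\C$ a
$\Q$-trilinear form invariant under the diagonal action of~$\Gamma$.  For
$u_i\in H^1(V;\E_i)$ and a component $Y$ of $\partial V$, put
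$\tau_Y=\langle\tau_*(u_1\cup u_2\cup u_3),[Y]\rangle$.  Since
$[\partial V]=0$ in $H_3(V)$,
\begin{equation}
\label{equation:sum}
\sum_{Y\subset\partial V}\tau_Y=0.
\end{equation}
If $\E$ is injective, then $H^1(-;\E)=\Hom_R(H_1(-;R),\E)$.  In particular
any homomorphism from a submodule of $H_1(V;R)$ to $\E$ extends to a class
in $H^1(V;\E)$.  Our task in this section is to find injective modules
which carry a nonzero~$\tau$.

\subsection{Residues}

Let $A$ be a free abelian group of finite rank, written multiplicatively.
For $p=\sum c_aa\in\Q A$ and a character $\chi\colon A\to\C^\times$, let
$d_\chi p=\sum c_a\chi(a)\otimes a\in\C\otimes A$.  This is the
differential of $p$ at $\chi$ in logarithmic coordinates.

\begin{lemma}
\label{lemma:residue}
Let $\chi_1,\chi_2,\chi_3$ be characters with $\chi_1\chi_2\chi_3=1$, such
that the kernel $\mathfrak p_i$ of $\chi_i\colon\Q A\to\C$ has height one.
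Let $p_i\in\mathfrak p_i$, and suppose that the vectors $d_{\chi_i}p_i$
are pairwise linearly independent.  Then the $\Q A$-modules
$\I_i=\Frac(\Q A)/(\Q A)_{\mathfrak p_i}$ are injective, and there is an
$A$-invariant trilinear form $\tau$ on $\I_1\times\I_2\times\I_3$ with
\[
\tau(r_1/p_1,\,r_2/p_2,\,r_3/p_3)=\chi_1(r_1)\chi_2(r_2)\chi_3(r_3)
\qquad(r_i\in\Q A).
\]
\end{lemma}

\begin{proof}
The ring $\O_i=(\Q A)_{\mathfrak p_i}$ is a discrete valuation ring, and
$p_i$ is a uniformizer since $d_{\chi_i}p_i\ne0$.  The module $\I_i$ is
divisible, hence injective, over~$\O_i$.  As $\O_i$ is flat over $\Q A$,
$\I_i$ is injective over~$\Q A$.

Consider the complex torus of all triples $(\chi_1',\chi_2',\chi_3')$ with
product one, and the functions $w_i=\chi_i'(p_i)$ on it.  A combination
$\sum c_i\,dw_i$ vanishes at the given triple exactly when the three
vectors $c_i\,d_{\chi_i}p_i$ are equal, which forces all $c_i=0$.  So
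$w_1,w_2,w_3$ extend to local coordinates $w_1,w_2,\ldots$ centered there.
For $x_i\in\Frac(\Q A)=\O_i[1/p_i]$, the function
$\chi_1'(x_1)\chi_2'(x_2)\chi_3'(x_3)$ expands as an element of
$\C[[w_1,w_2,\ldots]][1/w_1w_2w_3]$.  Let $\tau(x_1,x_2,x_3)$ be its
coefficient of $(w_1w_2w_3)^{-1}$.  This is zero if some $x_i$ lies in
$\O_i$, for then there is no pole along $w_i=0$.  It is $A$-invariant
since $\chi_1'\chi_2'\chi_3'=1$, and it has the stated values.
\end{proof}

\subsection{Laurent series}

Let $G=G_0\rtimes\langle t\rangle$ be a poly-$\Z$ group.  For a
$\Q G_0$-module $\I$, let $\I((t))$ be the space of series
$\sum_{k\ge k_0}t^kx_k$ with $x_k\in\I$.  It is a $\Q G$-module, where
$g\in G_0$ acts by $g\cdot t^kx=t^k(t^{-k}gt^k)x$.  Define $\I((t^{-1}))$
similarly.

\begin{lemma}
\label{lemma:laurent}
If $\I$ is injective over $\Q G_0$, then $\I((t))$ and $\I((t^{-1}))$ are
injective over~$\Q G$.
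\end{lemma}

\begin{proof}
We verify Baer's criterion for $\I((t))$.  Let $\mathfrak j$ be a left
ideal of $\Q G$ and $\Phi\colon\mathfrak j\to\I((t))$ a homomorphism.  Its
constant term $\varphi\colon\mathfrak j\to\I$ is $\Q G_0$-linear, and
$\Phi(y)=\sum t^k\varphi(t^{-k}y)$.  The skew polynomial ring
$R^+=\bigoplus_{k\ge0}t^k\Q G_0$ is Noetherian, so $\mathfrak j\cap R^+$
is finitely generated over~$R^+$.  Hence, for large $c$, $\varphi$
vanishes on $t^c(\mathfrak j\cap R^+)=\mathfrak j\cap t^cR^+$.  Since $\I$
is injective, $\varphi$ extends to a $\Q G_0$-linear map $\Q G\to\I$ which
vanishes on~$t^cR^+$.  The formula $y\mapsto\sum t^k\varphi(t^{-k}y)$ then
takes values in $\I((t))$ and extends~$\Phi$.
\end{proof}

For $m\ge1$ let $\Delta_m(t)=mt-(2m-1)+mt^{-1}$.  It is irreducible over
$\Q$, and its roots $\omega_m^{\pm1}$ lie on the unit circle.  Note that
$\omega_1$ is a primitive sixth root of unity.  If $m$ is prime, the
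Newton polygon shows that $\omega_m$ has nonzero valuation at the primes
above $m$, and is a unit at all other primes.

\begin{proposition}
\label{proposition:modules}
Let $A$ be an abelian normal subgroup of a poly-$\Z$ group $\Gamma$ with
$\Gamma/A$ poly-$\Z$, and $\psi\colon\Gamma\to\Z$ an epimorphism which
kills~$A$.  Let $a_1,a_2,a_3\in A$ be pairwise independent, and let
$m_1,m_2,m_3$ be primes.  Then there are injective $R$-modules $\E_i$,
elements $e_i\in\E_i$ with $\Delta_{m_i}(a_i)e_i=0$, and an invariant
trilinear form $\tau$ with the following properties.
\begin{enumerate}
\item $\tau(e_1,e_2,e_3)=1$, and $\tau(ge_1,e_2,e_3)=0$ for
$g\in\Gamma-A$.
\item For $g\ne e$ in $\Gamma$, the elements $g-1$ and $\Delta_m(g)$, with
$m\ne m_i$ a prime, act bijectively on~$\E_i$.
\item An element of $R$ which has exactly one term of least $\psi$-degree
acts injectively on~$\E_1$.
\end{enumerate}
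\end{proposition}

\begin{proof}
A triple of characters of $A$ with product one is a character of
$A^3/\text{diagonal}$.  Let $\hat a_i$ be the image there of $a_i$, placed
in the $i$th factor.  The $\hat a_i$ are independent, and the $i$th factor
meets their rational span only in multiples of~$\hat a_i$.  Indeed, in any
relation of either type, the diagonal element involved is a rational
multiple of two different $a_j$, and hence is trivial.  Choose a character
with value $\omega_{m_i}$ on $\hat a_i$, and with algebraically
independent values on elements completing the $\hat a_i$ to a rational
basis.  Then $\chi_i(\Q A)$ has transcendence degree $\rank A-1$, and
$\chi_i(g)$ is algebraic only if $g$ and $a_i$ are dependent.

Lemma~\ref{lemma:residue} applies with $p_i=\Delta_{m_i}(a_i)$, as
$d_{\chi_i}p_i$ is a nonzero multiple of~$a_i$.  Put $e_i=1/p_i\in\I_i$.
For $g\ne e$ in $A$, the number $\chi_i(g)$ is either transcendental, or
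has a power which is a nonzero power of~$\omega_{m_i}$.  In neither case
is it $1$ or a root of $\Delta_m$, $m\ne m_i$.  So (2) holds for $A$
and~$\I_i$.

Choose a subnormal series from $A$ to $\Gamma$ with infinite cyclic
quotients, whose last step is given by~$\psi$.  At each step
$G=G_0\rtimes\langle t\rangle$, replace the modules $\I_1,\I_2,\I_3$
obtained so far by $\I_1((t))$, $\I_2((t^{-1}))$, $\I_3((t))$, and extend
$\tau$ by
\[
\tau\Big(\sum t^kx_k,\sum t^ky_k,\sum t^kz_k\Big)=\sum_k\tau(x_k,y_k,z_k).
\]
The sum is finite because the first two series run in opposite directions,
and the new form is $G$-invariant.  The new modules are injective by
Lemma~\ref{lemma:laurent}.  Property (1) is clear, and (3) follows by
looking at the lowest term of a series.

For (2), a nonzero element of a domain acts surjectively on any injective
module, so only injectivity needs checking at each step.  If $g\notin G_0$,
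the terms of $g-1$ and of $\Delta_m(g)$ have distinct degrees in $t$, and
we look at the extreme term of a series.  If $g\in G_0$, it acts on each
coefficient by a conjugate of $g$, and the inductive hypothesis applies.
\end{proof}

\section{Grope and Whitney tower concordance to the Hopf link}

\begin{theorem}
\label{theorem:hopf}
For every $h\in\frac12\Z$ with $h>2$, there are links with two unknotted
components which are height $h$ grope concordant to the Hopf link, but not
height $h+0.5$ Whitney tower concordant to the Hopf link.
\end{theorem}

By \cite[Theorem~4.1]{Cha14b} we may assume that $h=N+1.5$ for an integer
$N\ge1$.  We will construct links which are height $N+1.5$ grope
concordant to $H$, and whose exteriors are not $N$-solvably cobordant
to~$E_H$.  For $N\ge2$ we construct knots at the same time, for use in
Section~\ref{section:knots}.

\subsection{Building blocks}

The group of a 2-bridge knot or link is generated by the meridians $x$ and
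$y$ of the two bridges.  In its exterior, plumb together two untwisted
annuli with cores $x$ and $y$ to form a genus one surface~$\Sigma$.  The
cores bound caps, on opposite sides of $\Sigma$, each meeting one bridge
once.  We call $\partial\Sigma$ the \emph{standard curve}.  It is
unknotted, and it represents a commutator of $x$ and~$y$.  So it normally
generates the commutator subgroup, and generates the Alexander module.

\subsubsection*{Twist knots}

Let $T_m$ be the twist knot with Alexander polynomial $\Delta_m$, and
$\alpha$ its standard curve.  The knot $T_1$ is a trefoil.  The rational
Alexander module of $T_m$ is the quadratic field
$\Q[t^{\pm1}]/(\Delta_m)$.  Since the Blanchfield pairing is nonsingular
and hermitian, $\Bl(\alpha,\alpha)=\kappa/\Delta_m$ for a nonzero
rational number~$\kappa$.

Suppose a homomorphism $\pi_1(M(T_m))\to\Gamma$ sends a meridian to an
element $a\ne e$ of an abelian normal subgroup~$A$.  Then its image is
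generated by $a$, and the module and pairing over $R$ are induced from the
classical ones \cite[Theorem~4.7]{Lei06}.  That is, $M(T_m)$ is acyclic
over $\K$, and
\begin{equation}
\label{equation:induced}
H_1(M(T_m);R)=R/R\Delta_m(a),\qquad
\Bl(\alpha,\alpha)=\kappa\,\Delta_m(a)^{-1},
\end{equation}
with generator~$\alpha$.

\begin{lemma}
\label{lemma:independence}
Let $\phi\colon\pi_1(V)\to\Gamma$ be admissible.  Suppose $\partial V$
contains $k$ copies of $M(T_m)$, all with the same orientation, whose
meridians map to nontrivial elements $a_1,\ldots,a_k$ of an abelian normal
subgroup~$A$.  Suppose $k=1$ or $m$ is prime.  Then their standard curves
$\alpha_1,\ldots,\alpha_k$ generate a submodule
$\bigoplus_jR/R\Delta_m(a_j)$ of $H_1(V;R)$.
\end{lemma}

\begin{proof}
Write $\Delta=\Delta_m$, and suppose $\sum r_j\alpha_j=0$ in $H_1(V;R)$.
By Lemma~\ref{lemma:isotropic} and \eqref{equation:induced},
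$\sum r_j\Delta(a_j)^{-1}\bar r_j\in R$.  Write $r_j=\sum_gr_{j,g}\,g$,
where $r_{j,g}\in\Q A$ and $g$ runs over coset representatives of~$A$.
Taking the component at the identity coset in the crossed product
$\Frac(\Q A)*(\Gamma/A)\subset\K$, we obtain
\[
\sum_{j,g}\frac{r_{j,g}\,\bar r_{j,g}}{\Delta(ga_jg^{-1})}\in\Q A.
\]

Let $a$ and $a'$ be two of the elements $ga_jg^{-1}$.  We claim that
either $a'=a^{\pm1}$, so that $\Delta(a')=\Delta(a)$, or $\Delta(a')$ is
prime to $\Delta(a)$.  This is clear if $a$ and $a'$ are independent, so
let $a'^{\,p}=a^q$ with $p,q\ne0$.  If $k=1$, then $a$ and $a'$ are
conjugate, so they have the same divisibility in $A$, and $p=\pm q$.  If
$m$ is prime and the two polynomials have a common zero, then
$\omega_m^p=\omega_m^{\pm q}$, and again $p=\pm q$.  This proves the
claim.

It follows that $\Delta(a)$ divides the sum of the
$r_{j,g}\bar r_{j,g}$ over those $(j,g)$ with $ga_jg^{-1}=a^{\pm1}$.  At a
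unitary character $\chi$ with $\Delta(\chi(a))=0$, this sum equals
$\sum|\chi(r_{j,g})|^2$, so each term vanishes.  Such characters are
Zariski dense in the zero set of the square-free polynomial $\Delta(a)$.
Hence $\Delta(ga_jg^{-1})$ divides $r_{j,g}$ for all $j$ and $g$, which
says that $r_j\in R\Delta(a_j)$.
\end{proof}

\subsubsection*{A seed link}

Let $S$ be the 2-bridge link with Schubert form $(18,7)$, and $\eta_1$ its
standard curve.  It has linking number $\pm1$, and we orient it so that
this is~$1$.  Let $\Lambda=\Q[x^{\pm1},y^{\pm1}]$ and $f=1-x+xy$.  The
polynomials $f$ and $\bar f$ are non-associate primes of~$\Lambda$.  The
following lemma is the counterpart of \cite[Lemma~4.4]{Cha14b}, where a
link with the same Alexander module is used.

\begin{lemma}
\label{lemma:seed}
\begin{enumerate}
\item $S$ is concordant to~$H$.  The union of $\eta_1$ and either
component of $S$ is a trivial link.
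\item $H_1(E_S;\Lambda)=\Lambda/(f\bar f)$, generated by~$\eta_1$.
\item $\pi_1(E_S)=\langle x,y\mid xw=wx\rangle$, where the Fox derivative
$\partial w/\partial y$ has exactly one term of least total degree.
\end{enumerate}
\end{lemma}

\begin{proof}
As an unoriented link, $S$ is given by the continued fraction
\[
-18/11=[-2,2,2,-2,2].
\]
One crossing change turns the middle entry into $0$, and
$[-2,2,0,-2,2]=0$ gives the trivial link.  The linking number changes, so
the crossing is between different components.  Thus $S$ bounds two
embedded disks in $D^4$ meeting in one point, and removing a ball around
this point gives a concordance to~$H$.  The components of $S$ are
unknotted, and compressing $\Sigma$ along one cap gives a disk bounded by
$\eta_1$ which misses the other component.  This proves~(1).

In the usual presentation of a 2-bridge link group
\cite[Chapter~12]{BZ03}, the $i$th letter of $w$ has exponent
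$(-1)^{\lfloor7i/18\rfloor}$:
\[
w=y\,x\,y^{-1}x^{-1}y^{-1}x\,y\,x^{-1}y^{-1}x^{-1}y\,x\,y^{-1}x^{-1}y^{-1}x\,y.
\]
The nine terms of $\partial w/\partial y$ abelianize, in order, to
\[
1-x-y^{-1}+xy^{-1}-y^{-1}+x^{-1}y^{-1}-y^{-1}-x^{-1}y^{-2}+y^{-2}
=-y^{-1}f\bar f.
\]
This gives~(3).  It also gives (2), since in the $\Z^2$-cover the boundary
of the 2-cell is $\partial w/\partial y$ times the cycle $[x,y]$, which
freely generates the 1-cycles.
\end{proof}

\subsection{Construction of examples}
\label{subsection:construction}

First let $N\ge2$, and fix distinct primes $m_1,m_2,m_3$.  Let
$Q=T_1\mathbin\#-T_1$, with the standard curve $\alpha$ in the first
summand.  Define
\[
J_{N-1}=\mathop{\#}_{i=1}^3\,(T_{m_i}\mathbin\#-T_{m_i}),\qquad
J_{j-1}=Q(\alpha,J_j)\quad(j=N-1,\ldots,1).
\]
Let $b_i$ be the standard curve of the summand~$T_{m_i}$.  In the
\emph{link case} let $L_0=S(\eta_1,J_1)$.  In the \emph{knot case} let
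$L_0=J_0$, regarded as a satellite of the unknot along its
meridian~$\eta_0$.  In both cases we write $\eta_j$ for the curve along
which $J_j$ is tied.  Inductively, $\eta_j$ lies in the $j$th derived
subgroup of $\pi_1(E_{L_0})$, and $b_i$ lies in the $N$th.  All the $J_j$
are slice, so $L_0$ is concordant to $H$ or to the unknot.  For $j\ge1$,
let $g_j$ be a meridian of the trefoil whose standard curve is $\eta_j$,
or let $g_1=x$ if $\eta_1$ is the standard curve of~$S$.

For $N=1$ let $L_0=S$, and let $b_1,b_2,b_3$ be parallel copies
of~$\eta_1$.

Let $\mu$ be a small meridian of $L_0$, on the $x$-component in the link
case.  Take a tree clasper $C$ in $E_{L_0}$ with two nodes and four
$0$-framed leaves, where $\mu$ and $b_1$ are joined to one node, and $b_2$
and $b_3$ to the other.  We base all curves along~$C$.  We choose the
homotopy classes of the edges as follows.
\begin{enumerate}
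\item[(C1)] For $N\ge2$, the based meridian of $T_{m_i}$ is
$g^{i-1}\eta_{N-1}g^{1-i}$, where $g=g_{N-1}$.
\item[(C2)] For $N=1$, the curves $b_1,b_2,b_3$ represent $\eta_1$,
$\eta_1$, $\mu^2\eta_1$ in $H_1(E_S;\Lambda)$.
\end{enumerate}

In the link case we impose one more condition.  Cut $E_{L_0}$ into pieces
along the satellite tori.  In each piece, compressing $\Sigma$ along a cap
gives a planar surface bounded by the standard curve and two meridians.
Starting from $b_2$, and filling in meridians by parallel copies of these
surfaces, we get an embedded disk $D$ with $\partial D=b_2$ which misses
the other leaves.  In the seed piece we compress along the $y$-cap, so
that $D$ misses the $x$-component.  We require the edges of $C$ to avoid
the interior of~$D$.  This is achieved by pushing intersection points
across $b_2$, which does not change homotopy classes in~$E_{L_0}$.

Let $L$ be obtained from $L_0$ by surgery along $C$ if $N\ge2$, and along
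$k\ge1$ parallel copies of $C$ if $N=1$.

We recall two clasper moves \cite[Proposition~2.7]{Hab00}; see also
\cite[Theorem~4]{CoT04}.  An edge may be replaced by a Hopf link of two
leaves.  If a leaf of a $\mathsf Y$-clasper bounds a disk which meets just
one strand, in one point, then the surgery band sums this strand with the
boundary of the genus one surface obtained by plumbing the other two
leaves.  Cutting the middle edge of $C$ and applying the second move in
two ways, we obtain two descriptions of surgery along~$C$.
\begin{enumerate}
\item[(a)] It is a band sum of $L_0$ with $\partial\Sigma_1$.  Here
$\Sigma_1$ has genus one and basis curves $b_1$ and $\partial\Sigma_2$,
and $\Sigma_2$ has genus one and basis curves $b_2$ and~$b_3$.
\item[(b)] It is a Borromean surgery on $E_{L_0}$ with leaves $b_1'$,
$b_2$, $b_3$, where $b_1'$ is a commutator of $\mu$ and~$b_1$.
\end{enumerate}
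We orient $\mu$ so that $b_1'=\pm(\mu-1)b_1$ in twisted homology, for
coefficient systems which are trivial on~$b_1$.

\begin{proposition}
\label{proposition:gropes}
In the link case $L$ has unknotted components, and is height $N+1.5$ grope
concordant to~$H$.  In the knot case $L$ bounds a grope of height $N+1.5$.
\end{proposition}

\begin{proof}
If we delete the $x$-component then $\mu$ bounds a disk disjoint from the
rest of the link and claspers.  If we delete the $y$-component then $b_2$
does.  In either case the surgery is trivial, and the remaining component
is a component of~$L_0$.  It is unknotted by Lemma~\ref{lemma:seed}~(1).

We describe the grope by its cross sections in $S^3\times[0,1]$,
following the method of \cite[Section~3]{CT07} and
\cite[Proposition~4.3]{Cha14b}.  Start with $L$, and use (a) to split off
$\partial\Sigma_1$ by a band move.  At a later level insert $\Sigma_1$,
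and continue with its basis curves, pushed to opposite sides.  Next insert
$\Sigma_2$ in the same way.  For $N=1$ do this for each of the $k$
claspers.  We are left with $L_0$ and the curves~$b_i$.

Each $b_i$ bounds a copy of $\Sigma$ in the innermost piece of~$E_{L_0}$.
Insert these surfaces at different levels.  After each insertion, slide
the two basis curves along the caps to parallel meridians on the outer
boundary of the piece, and leave them there.  These curves are parallels
of the standard curve in the next piece, and we treat them in the same
way, one at a time.  There are $N$ pieces, so the $b_i$ bound disjoint
gropes of height $N$ in the complement of~$L_0$.  They are framed, since
every attaching curve receives the zero framing from both of its surfaces.

Now the first stage has basis curves $b_1$ and $\partial\Sigma_2$, which
bound gropes of heights $N$ and $N+1$.  So we have a height $N+1.5$ grope
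concordance from $L$ to~$L_0$.  Finally attach the concordance from $L_0$
to $H$ or to the unknot.
\end{proof}

\subsection{Nontriviality of virtually nilpotent representations}
\label{subsection:tower}

Suppose that $W$ is an $N$-solvable cobordism from $E_L$ to $E_H$, or to
the unknot exterior in the knot case.  Let $Y_0=E_S\cup_\partial-E_H$ in
the link case, and $Y_0=S^1\times S^2$ in the knot case.  A satellite
construction with a connected sum is a sequence of satellite constructions
along parallel curves.  So $\partial W$ is obtained from $Y_0$ by
satellite constructions with knots $\pm T_m$, followed by the Borromean
surgeries~(b).  Attach the standard cobordisms to $W$ in the reverse
order.  We obtain a 4-manifold $V$ whose boundary consists of $Y_0$,
manifolds $M(\pm T_m)$, and one 3-torus for each clasper.

Let $\pi=\pi_1(V)$.  The leaves $b_1',b_2,b_3$ lie in~$\pi^{(N)}$.  By
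Lemma~\ref{lemma:gluing}, \emph{every homomorphism from $\pi$ to a
poly-$\Z$ group of derived length at most $N$ is admissible}.  Also,
$\Gamma_1=H_1(V)$ is freely generated by $x$ and $y$ in the link case, and
by $\eta_0$ in the knot case.

\begin{lemma}
\label{lemma:seed-survives}
In the link case, the annihilator of $\eta_1$ in $H_1(V;\Lambda)$ is
contained in $(f)$ or in~$(\bar f)$.
\end{lemma}

\begin{proof}
Invert all elements of $\Lambda$ prime to $f\bar f$.  Over the resulting
principal ideal domain, $E_H$ and the boundary tori are acyclic.  So the
first homology of $Y_0$ is cyclic of order $f\bar f$, generated by
$\eta_1$, with nonsingular Blanchfield pairing.  By
Lemma~\ref{lemma:isotropic}, $f\bar f$ divides $r\bar s$ for all $r$ and
$s$ in the annihilator.  This is impossible if $r\notin(f)$ and
$s\notin(\bar f)$.
\end{proof}

The usual quotients of $\pi$ by its rational derived series are too large
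for Section~\ref{section:triple}.  We use the roots of unity provided by
the trefoil and the seed link to find smaller ones.

\begin{proposition}
\label{proposition:tower}
For $2\le j\le N$, there is a quotient $\Gamma_j$ of $\pi$ which is
poly-$\Z$ and virtually nilpotent, and is an extension of $\Gamma_{j-1}$
by an abelian group~$A_j$, with the following property.  The elements
$g_{j-1}^{i}\eta_{j-1}g_{j-1}^{-i}$, $i=0,1,2$, map to pairwise
independent elements of~$A_j$.
\end{proposition}

\begin{proof}
Suppose that $\Gamma=\Gamma_{j-1}$ has been constructed.  Write
$\eta=\eta_{j-1}$ and $g=g_{j-1}$.  Since $\Gamma^{(j-1)}=\{e\}$, $\eta$
lies in the kernel $P$ of $\pi\to\Gamma$.  So it defines a class in the
finitely generated $R$-module $B=H_1(V;R)=H_1(P;\Q)$.

We first find a homomorphism $\theta\colon R\eta\to F$, where $\Gamma$
acts on $F$ through a finite quotient, such that $\theta(\eta)\ne0$ and
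$\Delta_1(g)\theta(\eta)=0$.  If $\eta$ is the standard curve of $S$, let
$F=\Q(\omega_1)$, with $x$ and $y$ acting by~$\omega_1$.  Both $f$ and
$\bar f$ act as zero, so $\theta(\eta)=1$ defines a homomorphism by
Lemma~\ref{lemma:seed-survives}.  Otherwise $\eta$ lies in a boundary
component $M(T_1)$, whose meridian $g$ is conjugate to~$\eta_{j-2}$.  By
induction $g$ maps to a nontrivial element of $A_{j-1}$, where
$A_1=\Gamma_1$.  So $R\eta=R/R\Delta_1(g)$ by
Lemma~\ref{lemma:independence}.  Subgroups of polycyclic groups are closed
in the profinite topology \cite[Chapter~1]{Seg83}.  Applying this to
$\langle g^6\rangle$, we find a finite quotient $\bar\Gamma$ in which the
order of $g$ is divisible by~$6$.  Take
$F=\Q\bar\Gamma/\Q\bar\Gamma\Delta_1(g)$ and $\theta(\eta)=1$.

In both cases $\Q[g]\theta(\eta)\cong\Q(\omega_1)$.  So $\theta(\eta)$,
$g\theta(\eta)$, $g^2\theta(\eta)$ are pairwise independent over~$\Q$.

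Choose a nilpotent normal subgroup $G$ of finite index in $\Gamma$ which
acts trivially on~$F$.  The augmentation ideal $\mathfrak a$ of $\Q G$ is
polycentral, so it has the Artin-Rees property \cite[Section~4.2]{MR01}.
Thus for some $c$,
\[
\mathfrak a^cB\cap R\eta\subset\mathfrak a\,R\eta\subset\Ker\theta.
\]
Let $P'$ be the kernel of $P\to B/\mathfrak a^cB$.  It is normal in $\pi$,
since $G$ is normal in~$\Gamma$.  Put $\Gamma_j=\pi/P'$ and $A_j=P/P'$.
The group $A_j$ is torsion-free abelian, and $G$ acts unipotently on it.
So the preimage of $G$ in $\Gamma_j$ is nilpotent.  It is finitely
generated, having finite index.  Hence $A_j$ is finitely generated and
$\Gamma_j$ is poly-$\Z$.  By the displayed inclusion, the three classes
remain pairwise independent in $B/\mathfrak a^cB$, and hence in~$A_j$.
\end{proof}

\subsection{Proof of the nonexistence of solvable cobordisms}
\label{subsection:nonexistence}

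We now contradict \eqref{equation:sum}.  The coefficients are constant on
a 3-torus coming from a clasper.  If its leaves are $c_1,c_2,c_3$, it
contributes
\begin{equation}
\label{equation:torus}
\tau_{T^3}=\pm\sum_{\sigma\in S_3}\sgn(\sigma)\,
\tau\big(u_1(c_{\sigma(1)}),u_2(c_{\sigma(2)}),u_3(c_{\sigma(3)})\big).
\end{equation}

\subsubsection*{The case $N\ge2$}

Let $\Gamma=\Gamma_N$ and $A=A_N$.  By (C1) and
Proposition~\ref{proposition:tower}, the meridians of the $T_{m_i}$ map to
pairwise independent elements $a_i\in A$.  Let $\psi\colon\Gamma\to\Z$
send $x$ and $y$, or $\eta_0$, to~$1$.  Take $\E_i$, $e_i$, and $\tau$
from Proposition~\ref{proposition:modules}.

\begin{lemma}
\label{lemma:vanishing}
For any classes $u_i\in H^1(V;\E_i)$, we have $\tau_Y=0$ for $Y=Y_0$ and
for every component $Y=M(\pm T_m)$.  Moreover, if $m\ne m_i$ is prime,
then $u_i$ vanishes on the standard curve of $M(\pm T_m)$.
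\end{lemma}

\begin{proof}
Let $Y=M(\pm T_m)$.  If the meridian is trivial in $\Gamma$, the
coefficients are constant on $Y$, and each $u_i|_Y$ is pulled back from a
circle.  Then both claims hold.  So assume that it maps to $a\ne e$.

If $m$ is prime, the meridian lies in $\pi^{(N-1)}$, so $a\in A$.  By
\eqref{equation:induced} and Proposition~\ref{proposition:modules}~(2),
$u_i|_Y=0$ unless $m=m_i$.  In particular at least two of the $u_i$ vanish
on~$Y$.

If $m=1$, then $\pi_1(Y)$ has a central element $z$ representing six times
a generator of~$H_1(Y)$.  The image of $\pi_1(Y)$ in $\Gamma$ is a
nontrivial poly-$\Z$ group, so it surjects onto~$\Z$.  Hence $z$ has
nontrivial image, and $z-1$ is bijective on~$\E_1$.  Any crossed
homomorphism satisfies $(z-1)u(\gamma)=(\gamma-1)u(z)$, so
$H^1(Y;\E_1)=0$.  The same argument applies to $S^1\times S^2$ and
to~$E_H$.

It remains to treat $Y_0=E_S\cup-E_H$.  The boundary tori have
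$H^0(-;\E_1)=0$, so by Mayer-Vietoris it suffices to show that
$H^1(E_S;\E_1)=0$.  Since $x-1$ is bijective on $\E_1$, any class is
represented by a crossed homomorphism $u$ with $u(x)=0$.  The relation
$xw=wx$ gives $(x-1)u(w)=0$, and therefore
$(\partial w/\partial y)\,u(y)=u(w)=0$.  By Lemma~\ref{lemma:seed}~(3) and
Proposition~\ref{proposition:modules}~(3), $u(y)=0$.
\end{proof}

By Lemma~\ref{lemma:independence}, $b_i$ generates a submodule
$R/R\Delta_{m_i}(a_i)$ of $H_1(V;R)$.  Since $\E_i$ is injective, there is
$u_i\in H^1(V;\E_i)$ with $u_i(b_i)=e_i$.  By Lemma~\ref{lemma:vanishing},
$u_i(b_j)=0$ for $j\ne i$.  The meridian $\mu$ is nontrivial in
$\Gamma_1$, so it does not map into~$A$.  Thus \eqref{equation:torus} and
Proposition~\ref{proposition:modules}~(1) give
\[
\tau_{T^3}=\pm\tau\big((\mu-1)e_1,e_2,e_3\big)=\pm1.
\]
All other terms of \eqref{equation:sum} vanish by
Lemma~\ref{lemma:vanishing}.  This is a contradiction, so $W$ does not
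exist.

\subsubsection*{The case $N=1$}

Here $\Gamma=\Z^2$, and $\partial V$ consists of $Y_0$ and $k$ tori.  Fix
a transcendental number $s$, and let $X_1,X_2,X_3$ be the roots of
\[
X^3-sX^2+(s+1)X-1.
\]
This polynomial is irreducible over $\Q(s)$, and $s\in\Q(X_i)$.  So the
$X_i$ are distinct and transcendental.  They satisfy
$\prod X_i=\prod(1-X_i)=1$.  Define $\chi_i(x)=X_i^{-1}$ and
$\chi_i(y)=1-X_i$.  Then $\chi_1\chi_2\chi_3=1$, each $\chi_i$ has kernel
$(f)$, and the vectors $d_{\chi_i}f=(-1,\,X_i^{-1}-1)$ are pairwise
independent.  The inverse characters have the same properties
for~$\bar f$.  So for each $p\in\{f,\bar f\}$, Lemma~\ref{lemma:residue}
gives a form $\tau$ on three copies of $\I=\Frac(\Lambda)/\Lambda_{(p)}$.

By Lemma~\ref{lemma:seed-survives} and injectivity, for some
$p\in\{f,\bar f\}$ there is $u\in H^1(V;\I)$ with $u(\eta_1)=1/p$.  Take
$u_1=u_2=u_3=u$.  By (C2) and \eqref{equation:torus}, each of the $k$
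parallel claspers contributes the same number
\[
d_p=\pm\det\big(\chi_i(\mu)-1,\ 1,\ \chi_i(\mu)^2\big)_{i=1,2,3}.
\]
This is a Vandermonde determinant in three distinct numbers, so
$d_p\ne0$.

Since $x-1$ and $y-1$ are bijective on $\I$, the boundary tori and $E_H$
are acyclic over~$\I$.  So $u|_{Y_0}$ comes from a unique class in
$H^1(E_S,\partial E_S;\I)\cong\Hom(\Lambda/(f\bar f),\I)$, and this class
is determined by $u(\eta_1)=1/p$.  Therefore $\tau_{Y_0}$ is a constant
$c_p$ which is independent of $W$ and~$k$.  Now \eqref{equation:sum} reads
$c_p+kd_p=0$.  Thus $W$ can exist for at most two values of~$k$, and we
choose any other value.

Together with Proposition~\ref{proposition:gropes}, this proves
Theorem~\ref{theorem:hopf}.\qed

\section{The solvable filtration of knots}
\label{section:knots}

\begin{theorem}
\label{theorem:knots}
\textup{(1)} For every $n\ge1$, $\F_{n.5}/\F_{n+1}$ contains a free
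abelian group of infinite rank, generated by knots which bound gropes of
height $n+2.5$ in~$D^4$.
\textup{(2)} $\F_{0.5}=\F_1$.
\end{theorem}

\subsection{Linear independence}

\begin{proof}[Proof of Theorem~\ref{theorem:knots}~\textup{(1)}]
Let $N=n+1\ge2$.  Let $K_1,K_2,\ldots$ be the knots constructed in
Section~\ref{subsection:construction} from pairwise disjoint triples of
primes.  By Proposition~\ref{proposition:gropes} they bound gropes of
height $n+2.5$, and so lie in~$\F_{n.5}$.  Suppose that a nontrivial
combination $\sum n_sK_s$ is $N$-solvable.  We may assume $n_1>0$.  Let
$m_1,m_2,m_3$ be the primes used for~$K_1$.

The zero-surgery manifold of the sum is obtained from $S^1\times S^2$ by
performing the constructions for all the summands along parallel
meridians.  Form $V$ as in Section~\ref{subsection:tower}; now there is a
3-torus for each summand.  Apply Proposition~\ref{proposition:tower} to
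the curves $\eta_j$ of the first copy of $K_1$, and choose $\E_i$, $e_i$,
and $\tau$ for this copy as before.  The proofs of
Proposition~\ref{proposition:tower} and Lemma~\ref{lemma:vanishing} are
unaffected by the additional boundary components.

Each copy of $K_1$ has a curve $b_1$ lying in a boundary component
$M(T_{m_1})$, and these components all have the same orientation.  If the
meridian of such a component is trivial in $\Gamma$, then its $b_1$ is
zero in $H_1(V;R)$.  The other copies of $b_1$ generate a direct sum, by
Lemma~\ref{lemma:independence}.  So we can choose $u_1$ to take the value
$e_1$ on the first copy of $b_1$, and zero on all other copies.  Choose
$u_2$ and $u_3$ as before.  By Lemma~\ref{lemma:vanishing}, $u_1$ also
vanishes on all curves $b_i$ belonging to primes other than~$m_1$.  Hence
$u_1$ vanishes on every 3-torus but the first.  The first contributes
$\pm1$ to \eqref{equation:sum}, and no other component contributes.  This
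is a contradiction.
\end{proof}

\subsection{Algebraically slice knots are $1$-solvable}

In this subsection let $\Lambda=\Z[t^{\pm1}]$, let $\mathcal S$ be the set
of $s\in\Lambda$ with $s(1)=\pm1$, and let
$B=\mathcal S^{-1}\Lambda/\Lambda$.  By Gauss's lemma $B$ has no
$\Z$-torsion.  On any module whose elements are each killed by some
element of $\mathcal S$, $1-t$ is invertible.  The next lemma says that,
in contrast with Lemma~\ref{lemma:residue}, $B$ carries no invariant
trilinear form.

\begin{lemma}
\label{lemma:coinvariants}
For $k=1,2,3$, the diagonal action of $t$ on $B^{\otimes k}$, the tensor
power over $\Z$, has zero coinvariants.
\end{lemma}

\begin{proof}
The case $k=1$ is clear.  For $k=2$ the coinvariants are
$B\otimes_\Lambda\bar B$.  This vanishes because $B$ is
$\mathcal S$-divisible and $\bar B$ is $\mathcal S$-torsion.

For $k=3$, let
$\O=\Z[t_1^{\pm1},t_2^{\pm1},t_3^{\pm1}]/(t_1t_2t_3-1)$.  Its
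localizations at maximal ideals are regular of dimension three.  Write $B$
as the direct limit of the $\Lambda[1/s]/\Lambda$, $s\in\mathcal S$.  By
right exactness, the coinvariants are the direct limit of the modules
\[
\O\Big[\frac1{s(t_1)s(t_2)s(t_3)}\Big]\Big/
\sum_{i<j}\O\Big[\frac1{s(t_i)s(t_j)}\Big]=H^3_{I_s}(\O),
\]
the local cohomology at $I_s=(s(t_1),s(t_2),s(t_3))$.  We show that the
limit vanishes at each maximal ideal~$\mathfrak m$.  Embed
$\O/\mathfrak m$ in $\overline{\mathbb F}_p$, and let $c_i$ be the image
of~$t_i$.  If some $c_i=1$, then $s(t_i)$ is a unit at $\mathfrak m$ for
every $s$, and we are done.  So assume all $c_i\ne1$.

Fix a reduction map from the ring of all algebraic integers onto
$\overline{\mathbb F}_p$.  Choose an algebraic integer $v_1$ reducing to
$(1-c_1)^{-1}$, and a root of unity $\varepsilon$ reducing to
\[
1-\frac1{1-c_1}-\frac1{1-c_2}=\frac{c_1c_2-1}{(1-c_1)(1-c_2)}\ne0.
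\]
Put $v_2=1-v_1-\varepsilon$ and $v_3=(v_1-1)(v_2-1)/\varepsilon$.  Then
each $v_i$ is an algebraic integer reducing to $(1-c_i)^{-1}$, and the
numbers $\tilde c_i=1-v_i^{-1}$ have product one and reduce to the~$c_i$.
So the kernel $\mathfrak q$ of $t_i\mapsto\tilde c_i$ is a prime of $\O$
strictly contained in~$\mathfrak m$.

Let $q$ be a monic integer polynomial vanishing at $v_1,v_2,v_3$.  Then
$s_0=(1-t)^{\deg q}\,q(1/(1-t))$ lies in $\mathcal S$ and vanishes at
the~$\tilde c_i$.  For every multiple $s\in\mathcal S$ of $s_0$ we have
$I_s\subset\mathfrak q$, so $\O_{\mathfrak m}/I_s$ has positive dimension.
The Hartshorne-Lichtenbaum theorem \cite[Theorem~3.1]{Har68} says that,
over a regular local ring of dimension $d$, $H^d_I$ vanishes whenever the
quotient by $I$ has positive dimension.  Thus
$H^3_{I_s}(\O)_{\mathfrak m}=0$ for a cofinal set of~$s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:knots}~\textup{(2)}]
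A knot $K$ in $\F_{0.5}$ is algebraically slice~\cite{COT03}.  Let
$M=M(K)$, and give it the spin structure which agrees with that of $S^3$
on~$E_K$.  We must find a spin 4-manifold $W$ bounded by $M$, with
$H_1(M)\cong H_1(W)$, and with a hyperbolic family in $H_2(W;\Lambda)$
mapping to a basis of~$H_2(W)$.  The self-intersection condition of
\cite{COT03} is then automatic, since $\Z$ has no 2-torsion.

\smallskip
\emph{A null-bordism.}  Choose a genus $g$ Seifert surface with a
symplectic basis of curves $\gamma_i,\gamma_i'$, such that the Seifert
form vanishes on the span of the~$\gamma_i$.  Let $\beta_i$ be the linking
dual of $\gamma_i'$, and let $P\subset H_1(M;\Lambda)$ be the submodule
generated by the~$\beta_i$.  It contains the classes of the~$\gamma_i$,
and the block form of the Seifert matrix shows that $P=P^\perp$ for the
Blanchfield pairing (cf.~\cite{Kea75}).  So the map
\[
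H_1(M;\Lambda)\to D=B^g,\qquad \xi\mapsto(\Bl(\xi,\beta_i))_i,
\]
has kernel~$P$.  It defines a homomorphism $\pi_1(M)\to D\rtimes\Z$.
Consider the Wang sequence
\[
\Ospin_3(D)\xrightarrow{1-t}\Ospin_3(D)\to\Ospin_3(D\rtimes\Z)\to\Ospin_2(D).
\]
The image of $[M]$ in the last group is the capped-off Seifert surface.
The $\gamma_i$ are trivial in $D$ and have Seifert self-linking zero.  So
this surface bounds a spin handlebody over $D$, and $[M]$ comes from the
cokernel of $1-t$.

The group $D$ is a union of free abelian groups of finite rank, and a
torus splits stably as a wedge of spheres.  So the Atiyah-Hirzebruch
spectral sequence collapses, and $\Ospin_3(D)$ has a natural filtration
with quotients $\bigwedge^3D$, $\bigwedge^2D\otimes\Z/2$, and
$D\otimes\Z/2$.  By Lemma~\ref{lemma:coinvariants}, $1-t$ is surjective on
each quotient, and hence on $\Ospin_3(D)$.  Therefore $M$ bounds a
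connected smooth spin 4-manifold $W$ over $D\rtimes\Z$.

The kernel of $H_1(W;\Lambda)\to D$ is finitely generated.  By spin
surgery on circles we may assume that it is zero.  Then $1-t$ is
invertible on $H_1(W;\Lambda)$, so $H_1(M)\cong H_1(W)$.  Also, the kernel
of $H_1(M;\Lambda)\to H_1(W;\Lambda)$ is exactly~$P$.  Since $M$ bounds
the spin trace of the zero-surgery, which has signature zero, the
signature of $W$ is divisible by $16$ by Rochlin's theorem.  We make it
zero by adding copies of $\pm K3$.

\smallskip
\emph{The intersection form.}  Let $\mathcal H=H_2(W;\Lambda)$.  We claim
that the adjoint $\mathcal H\to\mathcal H^*$ of the intersection form is
surjective.  The module $H_1(W;\Lambda)\subset D$ has no $\Z$-torsion, so
it has projective dimension at most one.  Thus
$\Ext^2(H_1(W;\Lambda),\Lambda)=0$.  By the universal coefficient spectral
sequence, any element of $\mathcal H^*$ is given by a class
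$\xi\in H^2(W;\Lambda)\cong H_2(W,M;\Lambda)$.  The boundary of $\xi$ lies
in~$P$.

The coordinates of the map to $D\rtimes\Z$ are classes
$u_i\in H^1(W;B)$, which restrict to $\Bl(-,\beta_i)$ on~$M$.  Their
Bocksteins in $H^2(W;\Lambda)$ are torsion, so they vanish
in~$\mathcal H^*$.  By the definition of $\Bl$, their boundaries are
$\pm\beta_i$.  After subtracting a combination of these Bocksteins, $\xi$
has zero boundary, and so comes from~$\mathcal H$.  This proves the claim.

The dual module $\mathcal H^*$ is projective, as $\Lambda$ has global
dimension two, and hence it is free~\cite{Swa78}.  So $\mathcal H$ is the
direct sum of its radical and a free module $F$ on which the form is
nonsingular.  Since $W$ has homology over $\Q(t)$ only in degree two, the
Euler characteristic gives $\rank F=b_2(W)$.  The form on
$\Z\otimes_\Lambda F$ is unimodular and $H_2(W)$ is free, so
$\Z\otimes_\Lambda F\cong H_2(W)$.  The form on $F$ is even because $W$ is
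spin, and it has signature zero.  As $L_4(\Z[\Z])\cong L_4(\Z)$ is
detected by the signature~\cite{Sha69}, the form is stably hyperbolic.
After adding copies of $S^2\times S^2$, a hyperbolic basis of $F$ exhibits
$W$ as a $1$-solution for~$K$.
\end{proof}

\end{document}
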